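\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{conj}[lemma]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ric}{\textup{Ric}}
\newcommand{\Out}{\textup{Out}}
\newcommand{\wt}{\widetilde}

\begin{document}
\title[Invariant metrics and rigidity]{Invariant metrics and rigidity of nonpositively curved K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a simply-connected complete K\"ahler manifold of nonpositive sectional curvature and bounded geometry. We prove that its Bergman, Kobayashi-Royden and K\"ahler-Einstein metrics exist and are uniformly equivalent to the background metric if and only if no limit of the manifold contains a flat complex line. Consequently, a compact K\"ahler manifold $M$ of nonpositive sectional curvature has $\chi(M,K_M)>0$ unless it has a Euclidean factor. For such $M$ we show that a continuous map from a compact K\"ahler manifold to $M$ is homotopic to a holomorphic map, provided it is holomorphic and surjective on one submanifold. It follows that an algebraic family through $M$ is isotrivial whenever its monodromy in $\Out(\pi_1M)$ is finite. In particular, $M$ is rigid if this group is finite.
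\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A closed Riemann surface of nonpositive curvature is either flat or covered by the unit disk. In the second case its universal cover has many square integrable holomorphic forms, and the surface cannot vary algebraically without monodromy. The curvature may vanish on a large set; all that matters is the absence of a flat plane.

In higher dimensions one studies the \emph{Cartan-Hadamard K\"ahler manifolds}, that is, the simply-connected complete K\"ahler manifolds with sectional curvature $K\le 0$. The problem of comparing them with bounded domains, when the holomorphic sectional curvature $H$ has a negative upper bound, goes back to H.~Wu \cite{Wu}. According to the recent examples in \cite{OA}, such a manifold need not be a bounded domain, even if $K$ is negatively pinched. The invariant metrics, however, behave well.

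\begin{theorem}[Greene-Wu \cite{GW}, Wu-Yau \cite{WY}]\label{th:WY}
If a Cartan-Hadamard K\"ahler manifold satisfies $-B\le K\le -A<0$, then its Bergman, Kobayashi-Royden and K\"ahler-Einstein metrics exist and are uniformly equivalent to the background metric.
\end{theorem}

The hypothesis excludes the polydisk and all bounded symmetric domains of higher rank, for which the conclusion is true. Our first result gives the exact condition. We say that a Cartan-Hadamard K\"ahler manifold $Y$ has \emph{bounded geometry} if its curvature tensor and each of its covariant derivatives are bounded. A \emph{limit} of $Y$ is a pointed smooth limit of $(Y,x_j)$ for some sequence of points $x_j$. A \emph{flat line} is a holomorphic isometric immersion of the Euclidean plane $\C$.

\begin{theorem}\label{th:main}
Let $(Y^n,\omega)$ be a Cartan-Hadamard K\"ahler manifold of bounded geometry. The following are equivalent.
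\begin{enumerate}[\upshape (i)]
\item No limit of $Y$ contains a flat line.
\item The Kobayashi-Royden metric is uniformly equivalent to $\omega$.
\item $Y$ has a K\"ahler-Einstein metric of Ricci curvature $-1$ which is uniformly equivalent to $\omega$.
\item The Bergman kernel form $\mathfrak B$ is uniformly equivalent to $\omega^n$, and the Bergman metric $\omega_{\mathfrak B}$ is uniformly equivalent to $\omega$.
\end{enumerate}
If they hold, then $Y$ is hyperconvex; that is, it has a bounded strictly plurisubharmonic exhaustion function.
\end{theorem}

Under Wu's hypothesis no bound on the derivatives of the curvature is needed.

\begin{theorem}\label{th:Wu}
Let $(Y^n,\omega)$ be a Cartan-Hadamard K\"ahler manifold with $-B\le K\le 0$ and $H\le -A<0$. Then $Y$ is hyperconvex, and \textup{(ii), (iii), (iv)} hold with constants depending only on $n$, $A$, and $B$.
\end{theorem}

The constructions of the Bergman metric in \cite{GW,CZ}, which develop the $L^2$ method of \cite{SY}, require all sectional curvatures to be negative near infinity. The results of \cite{Gr,CW} require the K\"ahler form to have a bounded primitive. We assume neither.

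For a compact K\"ahler manifold $M^n$ with $K<0$, Gromov \cite{Gr} proved that the universal cover has nonzero $L^2$ holomorphic forms in degree $n$ and in no other degree. When $K\le0$, the vanishing part was obtained by Jost-Zuo \cite{JZ} and Cao-Xavier \cite{CX}, and it gives $\chi(M,K_M)\ge 0$. Theorem~\ref{th:main} supplies the nonvanishing part. We say that $M$ has a \emph{Euclidean factor} if the de Rham decomposition of its universal cover $\wt M$ has one.

\begin{coro}\label{co:cpt}
For a compact K\"ahler manifold $M$ with $K\le 0$, the following are equivalent:
\textup{(a)} $M$ has no Euclidean factor;
\textup{(b)} $K_M$ is ample;
\textup{(c)} $M$ is Kobayashi hyperbolic;
\textup{(d)} $\wt M$ is hyperconvex;
\textup{(e)} $\wt M$ has a complete Bergman metric;
\textup{(f)} $\chi(M,K_M)>0$.
\end{coro}

The equivalence of (a) and (b), which we use, is due to Zheng \cite{Zh2} for real analytic metrics and to G.~Liu \cite{Liu} in general. For surfaces, (c) is also obtained in \cite{Zh2}.

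We now turn to rigidity. The guiding problem is the following.

\begin{conj}[Yau; see \cite{CYa}]\label{con:Yau}
A compact K\"ahler manifold of dimension at least two with negative sectional curvature has only one complex structure.
\end{conj}

The theorem of Calabi-Vesentini \cite{CV} concerns locally symmetric manifolds. The harmonic map method of Siu \cite{Siu} requires a sign on the complexified curvature, which is a stronger condition than a sign on $K$ in dimension at least three (see \cite{Zh1} for surfaces). We use the Bergman kernel in place of harmonic maps, and need only $K\le0$.

\begin{theorem}\label{th:ext}
Let $M$ be a compact K\"ahler manifold with $K\le 0$ and no Euclidean factor. Let $X$ be a compact K\"ahler manifold and $\phi:X\to M$ a continuous map. Suppose that the restriction of $\phi$ to some compact complex submanifold $Z$ is holomorphic and surjective. Then $\phi$ is homotopic to a holomorphic map which agrees with $\phi$ on $Z$.
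\end{theorem}

\begin{theorem}\label{th:iso}
Let $M$ be as in Theorem~\ref{th:ext}. Let $\mathcal X\to S$ be a smooth projective morphism over a connected quasi-projective variety, with one fiber biholomorphic to $M$. If the monodromy $\pi_1(S)\to\Out(\pi_1M)$ has finite image, then every fiber is biholomorphic to $M$.
\end{theorem}

No curvature condition is placed on the other fibers. Families of curves show that the hypothesis on the monodromy cannot be omitted.

\begin{coro}\label{co:rigid}
Let $M$ be as in Theorem~\ref{th:ext}. If $\Out(\pi_1M)$ is finite, then every small deformation of $M$ is biholomorphic to $M$. This is the case if $\dim M\ge2$ and $\pi_1M$ is hyperbolic relative to virtually abelian subgroups.
\end{coro}

These results compare complex structures within one family. They do not prove Conjecture~\ref{con:Yau} in its strong form, nor do we know whether $\Out(\pi_1M)$ is finite whenever $\wt M$ is irreducible of dimension at least two.

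The paper has two main ingredients. The first is Proposition~\ref{pr:rho}. When $K\le 0$, the logarithm of the distance function can fail to be strictly plurisubharmonic only in the radial complex direction, and we remove this degeneracy by a correction along the flow of $J\nabla r$. The second is Theorem~\ref{th:CdF}, a theorem of Castelnuovo-de Franchis type for $L^2$ holomorphic forms of arbitrary degree, which is proved by a family of complex Monge-Amp\`ere equations.

\medskip
\noindent\textbf{Notation and Convention.}
Manifolds are connected unless they arise as preimages. We normalize $dd^c=\sqrt{-1}\,\p\bar\p$, so that $du\wedge d^cu=\sqrt{-1}\,\p u\wedge\bar\p u$, $\Ric(\omega)=-dd^c\log\omega^n$, and $\omega_{\mathfrak B}=dd^c\log\mathfrak B$. For a real tangent vector $v$, $H(v)$ is the sectional curvature of the plane $v\wedge Jv$, and
\[
Lf(v)=\nabla^2f(v,v)+\nabla^2f(Jv,Jv)
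\]
is the Levi form of $f$. The letters $c$, $C$ denote positive constants which may change from line to line. We use freely Gaffney's theorem that $\int d\zeta=0$ on a complete manifold if $\zeta$ and $d\zeta$ are integrable. We also use the following result.

\begin{lemma}[{\cite[Theorem 4.4]{ChY}}]\label{le:CY}
Let $(Y^n,\omega)$ be a complete K\"ahler manifold with holomorphic charts of uniform size, in which $\omega$ is uniformly equivalent to the Euclidean metric and has uniformly bounded derivatives of each order. If $f$ and all its derivatives are bounded, then
\[
(\omega+dd^cu)^n=e^{u+f}\omega^n
\]
has a solution $u$, bounded with all its derivatives, such that $\omega+dd^cu$ is uniformly equivalent to $\omega$. The constants depend only on the given bounds.
\end{lemma}

\section{Plurisubharmonic functions and flat lines}

Let $Y$ be a Cartan-Hadamard K\"ahler manifold with $K\ge -B$. Fix $p\in Y$ and let $r=d(p,\cdot)$. \emph{All constants in this section are independent of $p$.} On $Y\setminus\{p\}$ we put
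\[
V=J\nabla r,\qquad h=\nabla^2r(V,V)\ge0 .
\]
The field $V$ is parallel along radial geodesics, and its flow $\Phi_\tau$ preserves $r$. By the Hessian Comparison Theorem, $V$ is uniformly Lipschitz on $\{r\ge1\}$, and
\begin{equation}\label{eq:P}
\nabla^2(r^2/2)=g+P,\qquad 0\le P\le\sqrt B\,r\,g .
\end{equation}
Let $\gamma$ be the geodesic from $p$ to $x$, and let $W$ be the Jacobi field along $\gamma$ which vanishes at $p$ and equals $V$ at $x$. Then
\begin{equation}\label{eq:index}
h(x)=\int_\gamma\big(|W'|^2+k(W)\big),\qquad k(W)=-R(W,\gamma',\gamma',W)\ge0 .
\end{equation}

\begin{lemma}\label{le:avg}
Suppose that $Y$ has bounded geometry and satisfies \textup{(i)}. There are constants $\delta,\ell,R_0>0$ such that
\[
\frac1\ell\int_0^\ell h(\Phi_\tau x)\,d\tau\ge\delta\qquad\textup{whenever } r(x)\ge R_0 .
\]
\end{lemma}

\begin{proof}
Otherwise there are points $p_j,x_j$ with $d(p_j,x_j)\ge2j$ such that, relative to $p_j$,
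\[
\int_{-j}^jh(\Phi_\tau x_j)\,d\tau\le j^{-3}.
\]
Define
\[
F_j(a+\sqrt{-1}\,\tau)=\exp_{\Phi_\tau x_j}(a\nabla r),\qquad -j\le a\le0,\quad|\tau|\le j .
\]
Then $\p_aF_j=\nabla r$, and $\p_\tau F_j$ is the Jacobi field $W$ associated with the point $\Phi_\tau x_j$. Since $|W|$ is convex, $|W|\le1$. By \eqref{eq:index} and the Cauchy-Schwarz inequality, $|W-V|^2\le j\,h(\Phi_\tau x_j)$. Hence the maps $F_j$ are uniformly Lipschitz, and
\[
\iint|\p_\tau F_j-J\p_aF_j|^2\,da\,d\tau\le 1/j .
\]
Recenter the rectangles at $-j/2$ and take $F_j(-j/2)$ as base points. A subsequence converges locally uniformly to a Lipschitz map $F$ from $\C$ to a limit of $Y$. The map $F$ solves the Cauchy-Riemann equation weakly, so it is holomorphic. Its restrictions to horizontal lines are unit speed geodesics. Thus $F$ is a flat line, contrary to (i).
\end{proof}

\begin{lemma}\label{le:kappa}
Suppose either that $Y$ has bounded geometry and satisfies \textup{(i)}, or that $H\le-A<0$. There are constants $\delta,R_1,C>0$ and a smooth function $\kappa$ with $|\kappa|+|\nabla\kappa|+|\nabla^2\kappa|\le C$, such that
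\[
L\kappa(\nabla r)\ge1\qquad\textup{on }\ \mathcal Z=\{r\ge R_1,\ h\le\delta/2\}.
\]
In the second case the constants depend only on $A$ and $B$.
\end{lemma}

\begin{proof}
Assume first $H\le-A$, and let $r(x)\ge1$. On the last unit segment of $\gamma$ we have $|W-V|^2\le h(x)$, and so
\[
k(W)\ge\tfrac12k(V)-k(W-V)\ge \tfrac12A-Bh(x).
\]
By \eqref{eq:index}, $h(x)\ge\delta\equiv A/(2+2B)$. With $R_1=1$ the set $\mathcal Z$ is empty, and we take $\kappa=0$.

In the first case let $\delta,\ell,R_0$ be as in Lemma~\ref{le:avg}. We begin by replacing $h$ with a Lipschitz function. Put $T=8/\delta$. For $r(x)>T+1$ let $q=\exp_x(-T\nabla r)$, and let $f(x)$ be the Hessian of $d(q,\cdot)$ at $x$ in the direction $V$. This is computed from the Jacobi equation on a segment of length $T$. As the curvature and its first derivative are bounded, $f$ is bounded and uniformly Lipschitz.

Let $U$ and $U+D$ be the Hessians of $r$ and of $d(q,\cdot)$, regarded as operators along the segment. Then $U\ge0$, $D\ge0$, and the Riccati equation gives $D'=-D^2-UD-DU$. The largest eigenvalue $\lambda$ of $D$ therefore satisfies $\lambda'\le-\lambda^2$, so that $\lambda\le1/T$ at $x$. Thus
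\[
h\le f\le h+\delta/8 .
\]

Where $r>R_0+T+1$, define
\[
\varphi=\frac1\ell\int_0^\ell(\ell-\tau)\,f\circ\Phi_\tau\,d\tau\ge0,
\qquad\textup{so that}\qquad
V\varphi=\frac1\ell\int_0^\ell f\circ\Phi_\tau\,d\tau-f .
\]
Both $\varphi$ and $V\varphi$ are bounded and uniformly Lipschitz. By Lemma~\ref{le:avg}, $V\varphi\ge3\delta/8$ wherever $h\le\delta/2$. Mollify $\varphi$ at a small scale $\epsilon$ in charts of uniform size, using a partition of unity with bounded derivatives. Since $V$, $\varphi$ and $V\varphi$ are Lipschitz, this changes $V\varphi$ by $O(\epsilon)$. Fixing $\epsilon$ and cutting off, we obtain a smooth function $\tilde\varphi\ge0$ on $Y$, bounded in $C^2$, with $V\tilde\varphi\ge\delta/4$ on $\mathcal Z$, where $R_1=R_0+T+4$. Let $\kappa=e^{\Lambda\tilde\varphi}$. On $\mathcal Z$,
\[
L\kappa(\nabla r)\ge\Lambda e^{\Lambda\tilde\varphi}\big(\Lambda(V\tilde\varphi)^2-C\big)\ge1
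\]
for a sufficiently large constant $\Lambda$.
\end{proof}

\begin{prop}\label{pr:rho}
Under either hypothesis of Lemma~\ref{le:kappa}, there is a smooth strictly plurisubharmonic function $\rho<0$ on $Y$, tending to $0$ at infinity, such that
\[
|\rho|+|\nabla\rho|+|\nabla^2\rho|\le C\ \textup{ on }Y,\qquad dd^c\rho\ge c\,\omega\ \textup{ on }B(p;1).
\]
\end{prop}

\begin{proof}
Let $s=(R^2+r^2)^{1/2}$, where $R\ge\max\{1,R_1,4/\delta\}$ is to be chosen. Write a tangent vector as $v=v'+v''$, with $v'$ in the span of $\nabla r$ and $V$, and $v''$ orthogonal to this span. Let $Q(v)=P(v,v)+P(Jv,Jv)$. By \eqref{eq:P},
\[
s^2L(\log s)(v)=2|v''|^2+\frac{2R^2}{s^2}|v'|^2+Q(v).
\]
We have $0\le Q(v)\le C_0s|v|^2$ with $C_0=1+2\sqrt B$, and $Q(v')=(rh-1)|v'|^2$. Since $C_0s\ge1$ and $Q(v)\ge\frac12Q(v')-Q(v'')$,
\[
Q(v)\ge\frac{Q(v)}{C_0s}\ge\frac{rh-1}{2C_0s}|v'|^2-|v''|^2 .
\]
Therefore
\begin{equation}\label{eq:logs}
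s^2L(\log s)(v)\ge|v''|^2+\Big(\frac{2R^2}{s^2}+\frac{rh-1}{2C_0s}\Big)|v'|^2 .
\end{equation}
The coefficient of $|v'|^2$ is nonnegative. It is at least $1$ where $r\le R$, and at least $\delta/(12C_0)$ where $r\ge R$ and $h\ge\delta/2$. Hence it has a positive lower bound, independent of $R$, outside $\mathcal Z$. On the other hand, $L\kappa(v)\ge-C|v|^2$ everywhere, and $L\kappa(v)\ge\frac12|v'|^2-C|v''|^2$ on $\mathcal Z$. We can thus fix small constants $\eta,c_1>0$, independent of $R$, so that
\[
s^2L(\log s)(v)+\eta L\kappa(v)\ge2c_1|v|^2\qquad\textup{on }Y .
\]

Let $\sigma=\log s+\eta\kappa/s^2$. Since $|\nabla s|\le1$ and $|\nabla^2s|\le C$, we have $L(\kappa/s^2)=s^{-2}L\kappa+O(s^{-3})$. Fix $R$ so large that
\[
L\sigma(v)\ge c_1|v|^2/s^2,\qquad|\nabla\sigma|\le2/s .
\]
Then $\rho=-e^{-\varepsilon\sigma}$, with $\varepsilon=c_1/8$, satisfies
\[
L\rho(v)\ge\varepsilon e^{-\varepsilon\sigma}(c_1-4\varepsilon)|v|^2/s^2 .
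\]
As $-\rho$ is comparable to $s^{-\varepsilon}$, all the assertions follow.
\end{proof}

\section{Invariant metrics and nonpositive curvature}\label{se:inv}

The passage from $\rho$ to the invariant metrics follows familiar lines (compare \cite{GW,Sib,CZ,WY}). We use the $L^2$ estimate in the following form \cite{De}. Let $\varphi$ be strictly plurisubharmonic on a complete K\"ahler manifold, and let $\theta$ be a $\bar\p$-closed $(n,1)$-form such that $dd^c\varphi\ge\omega$ near its support. Then $\theta=\bar\p w$ with $\int|w|^2e^{-\varphi}\le C(n)\int|\theta|^2e^{-\varphi}$, provided the right side is finite.

\begin{lemma}\label{le:inv}
Under either hypothesis of Lemma~\ref{le:kappa}, conditions \textup{(ii), (iii), (iv)} hold.
\end{lemma}

\begin{proof}
Each point $p$ is the center of a holomorphic chart $z$, mapping an open subset of $B(p;1)$ onto the unit ball, in which $\omega$ is uniformly equivalent to the Euclidean metric. For bounded geometry this is proved in \cite[Section 2]{WY}. If $-B\le K\le0$ and $H\le-A$, then by \cite[Section 3]{WY} the metric is uniformly equivalent to a K\"ahler metric whose curvature has bounded derivatives of all orders. Its unit balls have volume bounded below, so its injectivity radius is bounded below \cite{CGT}, and the same result applies.

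Let $\chi$ be a fixed cutoff function on the unit ball, equal to $1$ near $0$. By Proposition~\ref{pr:rho}, for a uniform constant $C_1$ the function
\[
G=C_1\rho+\chi(z)\log|z|^2
\]
is negative and strictly plurisubharmonic. On the chart it satisfies $dd^cG\ge\omega$ and $\big|G-\log|z|^2\big|\le C$.

Let $f$ be a holomorphic map from the unit disk to $Y$ with $f(0)=p$. The maximum principle gives $G(f(\zeta))\le\log|\zeta|^2$, and so $|f'(0)|_\omega\le C$. This bounds the Kobayashi-Royden metric from below. The chart bounds it from above, and (ii) follows.

Let $a(z)$ be a polynomial of degree at most one. Solve
\[
\bar\p w=\bar\p\chi\wedge a\,dz^1\wedge\dots\wedge dz^n
\]
with weight $(n+1)G$. Then $w$ vanishes to second order at $p$. Hence $\chi a\,dz^1\wedge\dots\wedge dz^n-w$ is a holomorphic form with the prescribed $1$-jet, whose $L^2$ norm is bounded by a uniform multiple of the size of the coefficients of $a$. By the extremal characterizations of the Bergman kernel and metric, $\mathfrak B\ge c\,\omega^n$ and $(\mathfrak B/\omega^n)\,\omega_{\mathfrak B}\ge c\,\omega$ at $p$. The Cauchy estimates bound the coefficient of $\mathfrak B$ and all its derivatives on $\{|z|\le1/2\}$. This gives (iv).

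The same estimates show that $\omega_{\mathfrak B}$ and $f=\log(\mathfrak B/\omega_{\mathfrak B}^n)$ satisfy the hypotheses of Lemma~\ref{le:CY}. The solution of $(\omega_{\mathfrak B}+dd^cu)^n=e^u\mathfrak B$ is the metric required in (iii).
\end{proof}

Theorem~\ref{th:Wu} follows from Proposition~\ref{pr:rho} and Lemma~\ref{le:inv}.

\begin{proof}[Proof of Theorem~\ref{th:main}]
It remains to show that each of (ii), (iii), (iv) fails if a limit $Y_\infty$ contains a flat line $F$.

Restrict $F$ to a large closed disk. Near its image, the complex structure of $Y_\infty$ is a smooth limit of structures pulled back from $Y$. The linearized Cauchy-Riemann operator on the disk has a bounded right inverse in H\"older spaces. By the implicit function theorem, the restriction of $F$ is a $C^1$ limit of holomorphic disks in $Y$. Since the radius is arbitrary, (ii) fails.

We \textbf{claim} that the Ricci form of $Y_\infty$ vanishes on $F$. Let $x$ be a $(1,0)$-vector tangent to $F$. The Gauss equation and $K\le0$ give $R(x,\bar x,x,\bar x)=0$. For a $(1,0)$-vector $y$, the condition $K\le0$ on the plane spanned by the real parts of $x+y$ and $\sqrt{-1}(x-y)$ reads
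\[
R(x,\bar x,x,\bar x)-2R(x,\bar x,y,\bar y)+R(y,\bar y,y,\bar y)\le0 .
\]
Scaling $y$ toward zero yields $R(x,\bar x,y,\bar y)\ge0$. The bisectional curvature is also nonpositive, so it vanishes. This proves the claim.

If (iii) or (iv) holds, then the bounded function $f=\log(\omega_{\textup{KE}}^n/\omega^n)$, respectively $f=\log(\mathfrak B/\omega^n)$, satisfies
\[
c\,\omega\le dd^cf-\Ric(\omega)\le C\omega .
\]
Its Laplacian is bounded, and so is its gradient. A limit of $f$ is therefore a bounded continuous function on $Y_\infty$ satisfying the same inequality. By the claim, its pullback by $F$ is a bounded function on $\C$ whose Laplacian has a positive lower bound. This is impossible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:cpt}]
By \cite{Liu}, a finite cover of a compact K\"ahler manifold of nonpositive bisectional curvature is, holomorphically and metrically, a flat torus bundle over a manifold with ample canonical bundle. Thus (a) implies (b).

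Assume (b). By the theorem of Aubin and Yau, $\wt M$ satisfies (iii), so (c), (d), (e) follow from Theorem~\ref{th:main}. An $L^2$ holomorphic $q$-form $\alpha$ on $\wt M$ is closed. If $q<n$, then, as $\nabla\rho$ is bounded,
\[
\int_{\wt M}dd^c\rho\wedge\alpha\wedge\bar\alpha\wedge\omega^{n-q-1}=0,
\]
and hence $\alpha=0$. By the $L^2$ index theorem \cite{At}, $\chi(M,K_M)$ is a positive multiple of $\int_M\mathfrak B$. This gives (f).

Conversely, suppose $\wt M=\C^k\times Y'$ isometrically, with $k\ge1$. Then all Chern numbers of $M$ vanish, and $\wt M$ has no nonzero $L^2$ holomorphic $n$-form. It also contains a closed copy of $\C$. So each of (b)--(f) fails.
\end{proof}

\section{Holomorphic forms and the Monge-Amp\`ere equation}

Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $N$, and let $Y\to X$ be a Galois covering with group $\Gamma$. Let $E\subset X$ be a smooth hypersurface, with preimage $\wt E\subset Y$. No curvature assumption is made in this section.

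\begin{theorem}\label{th:CdF}
Let $1\le n\le N-1$. Suppose that $\wt E$ carries a smooth function $\varrho$ such that $d\varrho$ and $\eta=dd^c\varrho$ are bounded, and
\[
d\varrho\wedge d^c\varrho\le C\eta,\qquad\eta^n\not\equiv0 .
\]
Then at every point of $Y$, any two $L^2$ holomorphic $n$-forms on $Y$ are multiples of one decomposable form.
\end{theorem}

For $1$-forms, compare the $L^2$ Castelnuovo-de Franchis theorem in \cite{NR}. The vanishing theorems of \cite{Gr,JZ,CX,DW} need an exact semipositive form on the whole covering. Here such a form is given on one hypersurface only, and it need not extend. We transfer its positivity to $Y$ by solving an equation.

Fix a smooth compactly supported function $0\le\chi\le1$ on $Y$. For $0<t\le1$, Lemma~\ref{le:CY} applied to $t\omega$ gives a solution $\psi=\psi_t$ of
\[
\omega_t^N=e^{\psi}\,(t^N+t^{N-n}\chi)\,\omega^N,\qquad\omega_t=t\omega+dd^c\psi>0 .\tag*{$(\textup{MA})_t$}
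\]
For each $t$, the function $\psi$ is bounded with all its derivatives, and $\omega_t$ is uniformly equivalent to $\omega$. By the Omori-Yau maximum principle, $u\equiv-\psi\ge0$. Put
\[
f=t^N+t^{N-n}\chi,\qquad\Theta=\sum_{j=0}^{N-1}\omega_t^j\wedge(t\omega)^{N-1-j}.
\]
The form $\Theta$ is closed and positive, and the equation can be written as
\begin{equation}\label{eq:lin}
-dd^cu\wedge\Theta+(1-e^{-u})f\,\omega^N=t^{N-n}\chi\,\omega^N .
\end{equation}

\begin{lemma}\label{le:energy}
For each $t$ and each compact set $D\subset Y$, we have $\sum_{\gamma\in\Gamma}|u|_{C^2(\gamma D)}<\infty$. Moreover, with $C$ independent of $t$,
\begin{equation}\label{eq:energy}
\int_Yu\,\omega_t^j\wedge(t\omega)^{N-j}\le Ct^{N-n},\qquad0\le j\le N .
\end{equation}
\end{lemma}

\begin{proof}
Fix $t$, and regard \eqref{eq:lin} as a uniformly elliptic linear equation for $u$ with zeroth order coefficient $a=f(1-e^{-u})/u$. This coefficient is smooth, has bounded derivatives, and has a positive lower bound. Let $u_k$ solve the linear equation with zero boundary values on the members of a smooth exhaustion of $Y$. Then $0\le u_k\le u_{k+1}\le u$. Since $\Theta$ is closed and the outward derivative of $u_k$ is nonpositive, Stokes' theorem gives
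\[
\int a\,u_k\,\omega^N\le t^{N-n}\int\chi\,\omega^N .
\]
The limit of $u_k$ is a bounded solution, and it equals $u$ by the Omori-Yau maximum principle. Thus $u\in L^1(Y)$. Away from the support of $\chi$, the interior estimates bound the $C^2$ norm of $u$ on a unit ball by its $L^1$ norm on the doubled ball. This proves the first assertion, which justifies all the integrations by parts in this section.

Let $e_j$ be the integral in \eqref{eq:energy}. Then
\[
e_{j+1}-e_j=\int_Ydu\wedge d^cu\wedge\omega_t^j\wedge(t\omega)^{N-1-j}\ge0 .
\]
Using $ue^{-u}\le1-e^{-u}$ and integrating \eqref{eq:lin}, we obtain
\[
e_N=\int_Yue^{-u}f\,\omega^N\le\int_Y(1-e^{-u})f\,\omega^N=t^{N-n}\int_Y\chi\,\omega^N .\qedhere
\]
\end{proof}

\begin{lemma}\label{le:L1}
The functions $\psi_t$ are bounded in $L^1_{\textup{loc}}(Y)$, uniformly in $t$.
\end{lemma}

\begin{proof}
We first restrict \eqref{eq:energy} to $\wt E$. By the Poincar\'e-Lelong formula, $[E]=\theta+dd^cg$ on $X$, where $\theta$ is smooth and $g\le0$ is integrable. By \eqref{eq:lin}, $-dd^cu\wedge\Theta\le t^{N-n}\chi\,\omega^N$. Hence,
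\begin{align*}
\int_{\wt E}u\,\Theta&=\int_Yu\,\Theta\wedge\theta+\int_Yg\,dd^cu\wedge\Theta\\
&\le\frac Ct\sum_{j=0}^{N-1}e_j+t^{N-n}\int_Y|g|\,\chi\,\omega^N\le Ct^{N-n-1}.
\end{align*}
Keeping only the term $j=n$ of $\Theta$ yields
\begin{equation}\label{eq:onE}
\int_{\wt E}u\,\omega_t^n\wedge\omega^{N-1-n}\le C .
\end{equation}

We next replace the factors $\omega_t$ by $\eta$ one at a time, as in B\l ocki's inequality \cite{Bl}. For $1\le k\le n$, let $S=\eta^{k-1}\wedge\omega_t^{n-k}\wedge\omega^{N-1-n}$ and $I=\int_{\wt E}u^{k+1}\eta\wedge S$. By the Cauchy-Schwarz inequality and the hypothesis on $\varrho$,
\[
I=-(k+1)\int_{\wt E}u^k\,du\wedge d^c\varrho\wedge S
\le CI^{1/2}\Big(\int_{\wt E}u^{k-1}du\wedge d^cu\wedge S\Big)^{1/2}.
\]
On the other hand,
\[
k\int_{\wt E}u^{k-1}du\wedge d^cu\wedge S=\int_{\wt E}u^k(\omega_t-t\omega)\wedge S\le\int_{\wt E}u^k\,\omega_t\wedge S .
\]
Thus $I\le C\int_{\wt E}u^k\omega_t\wedge S$. Starting from \eqref{eq:onE} and taking $k=1,\dots,n$, we obtain
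\[
\int_{\wt E}u^{n+1}\eta^n\wedge\omega^{N-1-n}\le C .
\]
The measure in this integral is nonzero and independent of $t$. So there is a compact set on which $\sup\psi_t\ge-C$ for all $t$. Since $\psi_t\le0$, $dd^c\psi_t\ge-\omega$, and $Y$ is connected, the lemma follows from the compactness theorem for plurisubharmonic functions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:CdF}]
Let $\alpha,\beta$ be $L^2$ holomorphic $n$-forms on $Y$. They are closed, so
\[
T=(\sqrt{-1})^{n^2}(\alpha\wedge\bar\alpha+\beta\wedge\bar\beta)\wedge\omega^{N-n-1}
\]
is a closed integrable semipositive form. Consequently,
\begin{equation}\label{eq:T}
\int_YT\wedge\omega_t=t\int_YT\wedge\omega\le Ct .
\end{equation}
We view $T$ as the hermitian form $\lambda\mapsto\sqrt{-1}\,\lambda\wedge\bar\lambda\wedge T/\omega^N$ on $(1,0)$-covectors. Up to a constant, it is $|\lambda\wedge\alpha|^2+|\lambda\wedge\beta|^2$.

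Suppose that $T$ has rank $m$ at a point $y$. Choose a small ball $U$ about $y$ on which the $m$ largest eigenvalues have a positive lower bound, and take $\chi=1$ on $U$. At a point of $U$, use a unitary frame diagonalizing $T$. Then $m$ diagonal entries of $\omega_t$ are bounded by $C\,T\wedge\omega_t/\omega^N$. By Hadamard's inequality,
\[
e^{\psi}t^{N-n}\le\frac{\omega_t^N}{\omega^N}\le C\Big(\frac{T\wedge\omega_t}{\omega^N}\Big)^m(\textup{tr}_\omega\omega_t)^{N-m}\qquad\textup{on }U .
\]
Lemma~\ref{le:L1} gives $\int_U\textup{tr}_\omega\omega_t\le C$ and, by Jensen's inequality, $\int_Ue^{\psi/N}\ge c$. We take $N$th roots and integrate over $U$. H\"older's inequality and \eqref{eq:T} yield
\[
c\,t^{(N-n)/N}\le C\,t^{m/N}.
\]
Letting $t\to0$, we conclude that $m\le N-n$. Hence there are $n$ independent covectors $\lambda_i$ at $y$ with $\lambda_i\wedge\alpha=\lambda_i\wedge\beta=0$. Both forms are then multiples of $\lambda_1\wedge\dots\wedge\lambda_n$.
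\end{proof}

\section{Bergman kernel and holomorphic maps}

The goal of this section is to prove Theorem~\ref{th:ext}. Let $n=\dim M$ and $\Gamma=\pi_1M$. Let $\mathcal H$ be the Hilbert space of $L^2$ holomorphic $n$-forms on $\wt M$, and let $\mathbb P$ be the space of lines in $\mathcal H^*$. By Corollary~\ref{co:cpt} and Theorem~\ref{th:main}, $\wt M$ satisfies (i), so it carries the function $\rho$ of Proposition~\ref{pr:rho}.

\begin{lemma}\label{le:emb}
Evaluation defines an equivariant closed holomorphic embedding $\iota:\wt M\to\mathbb P$.
\end{lemma}

\begin{proof}
The argument of Lemma~\ref{le:inv}, with poles at two points, shows that $\mathcal H$ generates the $1$-jets at any two distinct points simultaneously. Hence $\iota$ is an injective immersion. Since $\Gamma$ acts properly on $\wt M$, we have $\langle\gamma v,w\rangle\to0$ as $\gamma\to\infty$, uniformly for $v,w$ in compact subsets of $\mathcal H^*$. If $x_j$ stays in a compact set and $\iota(\gamma_jx_j)$ converges, then $\gamma_j$ therefore takes finitely many values. As $M$ is compact, $\iota$ is proper.
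\end{proof}

We may assume $Z\ne X$, and we make two reductions. First, $\phi$ lifts to the covering of $M$ corresponding to $\phi_*\pi_1X$. The image of $Z$ there is a compact analytic set of dimension $n$, so this covering is finite. Replacing $M$ by it, we may assume that $\phi_*$ is onto.

Second, we replace $X$ by its blow-up along $Z$, and $Z$ by the exceptional divisor $E$. A holomorphic map on the blow-up which agrees with $\phi$ on $E$ descends to $X$. Since $M$ is aspherical, it suffices to find such a map inducing $\phi_*$ on fundamental groups.

We may take $\phi$ smooth. Let $Y\to X$ be the $\Gamma$-covering induced by $\phi$, and let $\tilde\phi:Y\to\wt M$ be the equivariant lift. The function $\varrho=e^\rho\circ\tilde\phi|_{\wt E}$ satisfies the hypotheses of Theorem~\ref{th:CdF}.

\begin{lemma}\label{le:sharp}
There is a bounded equivariant linear map $\alpha\mapsto\alpha^\sharp$ from $\mathcal H$ to the space of $L^2$ holomorphic $n$-forms on $Y$, such that $\alpha^\sharp$ and $\tilde\phi^*\alpha$ have the same pullback to $\wt E$.
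\end{lemma}

\begin{proof}
The form $a=\tilde\phi^*\alpha$ is closed. By the Cauchy estimates and the equivariance of $\tilde\phi$, it belongs to every Sobolev space $W^{k,2}(Y)$, with norm at most $C_k\|\alpha\|$. Let $a_0$ be its harmonic projection, and let $\alpha^\sharp$ be the $(n,0)$-part of $a_0$. Since $Y$ is complete and K\"ahler, $\alpha^\sharp$ is holomorphic and closed.

By the spectral theorem, $e^{-\tau\Delta}a\to a_0$ in every Sobolev norm as $\tau\to\infty$. Also,
\[
a-e^{-\tau\Delta}a=d\int_0^\tau d^*e^{-s\Delta}a\,ds ,
\]
where the integral belongs to every Sobolev space. Restricting to $\wt E$, we see that $a_0-a$ is there an $L^2$ limit of differentials of $L^2$ forms. Now $\beta=(\alpha^\sharp-a)|_{\wt E}$ is a closed $L^2$ holomorphic $n$-form. By comparing types and applying Gaffney's theorem,
\[
\int_{\wt E}\beta\wedge\bar\beta\wedge\omega^{N-1-n}=\int_{\wt E}(a_0-a)\wedge\bar\beta\wedge\omega^{N-1-n}=0 ,
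\]
where $N=\dim X$. Hence $\beta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:ext}]
By Theorem~\ref{th:CdF}, the forms $\alpha^\sharp$ generate a coherent subsheaf of rank one in $\Omega_Y^n$. It is invariant under $\Gamma$, so it descends to $X$. By Hironaka's theorem there is a composition $\mu:X'\to X$ of blow-ups with smooth centers, such that the pullback of this sheaf is a line bundle modulo torsion. On the induced covering $Y'$ of $X'$, the line bundle is generated by the sections $\alpha^\sharp$. Evaluation therefore defines an equivariant holomorphic map $\Psi:Y'\to\mathbb P$.

We \textbf{claim} that $\Psi(Y')\subset\iota(\wt M)$. Choose $y\in\wt E$ at which $\tilde\phi|_{\wt E}$ is a submersion, and choose $\alpha_0\in\mathcal H$ not vanishing at $\tilde\phi(y)$. Near $y$, the form $\alpha_0^\sharp$ is closed, decomposable and nowhere zero, so its kernel is a holomorphic foliation of codimension $n$. For $\alpha\in\mathcal H$ write $\alpha^\sharp=f_\alpha\alpha_0^\sharp$. Then $df_\alpha\wedge\alpha_0^\sharp=0$, so $f_\alpha$ is constant on the local leaves. Thus $\Psi$ is defined near $y$ in $Y$, and is constant on these leaves.

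The pullback of $\alpha_0^\sharp$ to $\wt E$ does not vanish at $y$. Hence $\wt E$ is transverse to the foliation and meets every nearby leaf. By Lemma~\ref{le:sharp}, $\Psi=\iota\circ\tilde\phi$ on $\wt E$ near $y$. It follows that $\Psi$ maps a nonempty open set into $\iota(\wt M)$. This is a closed complex submanifold by Lemma~\ref{le:emb}, and the claim follows from the identity theorem.

The equivariant map $\iota^{-1}\circ\Psi$ descends to a holomorphic map $X'\to M$. The fibers of $\mu$ are connected by chains of rational curves, and $M$ contains no rational curve. So the map descends further to a holomorphic map $X\to M$. By equivariance it induces $\phi_*$. It agrees with $\phi$ on an open subset of $E$, and hence on all of $E$.
\end{proof}

\section{Deformations and the fundamental group}

Let $M$ be as in Theorem~\ref{th:ext}, and let $\Gamma=\pi_1M$. We recall some consequences of $K\le0$ (see \cite[Chapters II.6 and II.7]{BH}). The group $\Gamma$ is torsion-free. Its center is trivial, as $M$ has no Euclidean factor. An element $\gamma\ne1$ has translation length $|\gamma|>0$, and the union of its axes is a product with a line. The centralizer of $\gamma$ acts on this line by translations.

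For $\delta$ commuting with $\gamma$, let $\langle\gamma,\delta\rangle$ be $|\gamma|$ times the signed length of this translation, and put $\langle1,\delta\rangle=0$. This quantity is additive in $\delta$ and invariant under simultaneous conjugation. By the Flat Torus Theorem, it is the inner product of the translation vectors of $\gamma$ and $\delta$ on a common invariant flat. In particular,
\begin{equation}\label{eq:polar}
\langle\gamma,\gamma\rangle-\langle\gamma,\delta\rangle-\langle\delta,\gamma\rangle+\langle\delta,\delta\rangle=|\gamma\delta^{-1}|^2 .
\end{equation}
The next lemma is a nonabelian form of Zariski's lemma on the components of a fiber.

\begin{lemma}\label{le:mer}
Let $f:X\to\overline S$ be a morphism with connected fibers from a projective manifold onto a smooth curve. Suppose that $f$ is smooth over a Zariski open set $S\ne\emptyset$, and that the other fibers have simple normal crossing support. Let $\lambda:\pi_1(f^{-1}S)\to\Gamma$ be a homomorphism which maps the fundamental group of a smooth fiber onto $\Gamma$. Then $\lambda$ factors through $\pi_1X$.
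\end{lemma}

\begin{proof}
We must show that $\lambda$ kills the meridian of each component of $X\setminus f^{-1}S$. Cutting by general hyperplane sections, we may assume that $X$ is a surface. Indeed, the surface meets every component transversally, and the surjectivity is preserved by the Lefschetz theorem.

Let $\sum m_iC_i$ be a fiber over $\overline S\setminus S$, and let $U$ be the preimage of a small punctured disk about its image. Up to homotopy, $U$ is a union of circle bundles $P_i$, whose bases are the curves $C_i$ with disks about the nodes removed. They are glued along one torus for each node (see \cite{Mu}). The meridian $\mu_i$ of $C_i$ is the fiber of $P_i$, and is central in $\pi_1P_i$. For a node $x\in C_i$, let $C_{j(x)}$ be the other component through $x$, and let $\mu_x$ be its meridian on the torus at $x$. Then
\begin{equation}\label{eq:rel}
(C_i^2)\,\mu_i+\sum_{x\in C_i}\mu_x=0\ \textup{ in }H_1(P_i),\qquad(C_i^2)\,m_i+\sum_{x\in C_i}m_{j(x)}=0 .
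\end{equation}

Let $m$ be a common multiple of the $m_i$, and put $\delta_i=\lambda(\mu_i)^{m/m_i}$. The image of $\pi_1P_i$ centralizes $\delta_i$, so $\langle\delta_i,\lambda(\cdot)\rangle$ is a homomorphism on $H_1(P_i)$. Applying it to \eqref{eq:rel} and eliminating $(C_i^2)$ gives
\[
\sum_{x\in C_i}m_{j(x)}\big(\langle\delta_i,\delta_i\rangle-\langle\delta_i,\delta_{j(x)}\rangle\big)=0 .
\]
In each term the two elements are computed with a base point on the torus at $x$, where they commute. Multiply by $m_i$ and sum over $i$. By \eqref{eq:polar},
\[
\sum_{i<j}\ \sum_{x\in C_i\cap C_j}m_im_j\,|\delta_i\delta_j^{-1}|^2=0 .
\]
Hence $\delta_i=\delta_j$ at every node.

Consider the local system of groups on $U$ with fiber $\Gamma$, on which $\pi_1U$ acts by conjugation through $\lambda$. Each $\delta_i$ is a section over $P_i$, and we have shown that these sections glue. The resulting element commutes with $\lambda(\pi_1U)$. This group is $\Gamma$, because $U$ contains a smooth fiber. Since the center of $\Gamma$ is trivial, $\delta_i=1$. Since $\Gamma$ is torsion-free, $\lambda(\mu_i)=1$.
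\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:iso}]
Any two points of $S$ are joined by a chain of irreducible curves, so we may assume that $S$ is a smooth curve. After a finite covering, the monodromy in $\Out(\Gamma)$ is trivial. The kernel of $\Gamma\to\pi_1\mathcal X$ is central, and hence trivial. Thus $\Gamma$ is a normal subgroup on which $\pi_1\mathcal X$ acts by inner automorphisms. This action defines a homomorphism $\lambda:\pi_1\mathcal X\to\Gamma$ which is the identity on $\Gamma$.

Compactify the family to $X\to\overline S$ as in Lemma~\ref{le:mer}. Then $\lambda$ factors through $\pi_1X$. Since $M$ is aspherical, $\lambda$ is induced by a continuous map $\phi:X\to M$ whose restriction to the fiber $M$ is the identity. By Theorem~\ref{th:ext}, we may take $\phi$ holomorphic.

Let $M'$ be any fiber over $S$. It is diffeomorphic to $M$, and $\phi|_{M'}$ induces an isomorphism of fundamental groups. So $\phi|_{M'}$ is a homotopy equivalence, and has degree one. It contracts no curve, because a curve in a compact K\"ahler manifold has nonzero homology class. A finite holomorphic map of degree one onto a complex manifold is biholomorphic.
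\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:rigid}]
By Corollary~\ref{co:cpt}, $K_M$ is ample. A sufficiently high power of the canonical bundle embeds $M$ and its small deformations in one projective space, where they define nearby points of the Hilbert scheme. Apply Theorem~\ref{th:iso} to the connected component through $M$ of the open subset which parametrizes smooth subvarieties. This proves the first assertion.

Now let $n=\dim M\ge2$, and let $\Gamma$ be hyperbolic relative to virtually abelian subgroups. If $\Out(\Gamma)$ were infinite, then $\Gamma$ would split over a virtually abelian subgroup $A$, by \cite{BS}. The group $A$ acts cocompactly on a flat in $\wt M$. A flat of real dimension greater than $n$ has a complex line in its tangent space, and so contains a flat line, as $J$ is parallel. By (i), the flat of $A$ thus has dimension at most $n$. Since $n<2n-1$, we get $H_{2n-1}(A;\mathbb Q)=0$.

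The vertex groups of the splitting have infinite index, so their homology vanishes in degree $2n$. The Mayer-Vietoris sequence then gives $H_{2n}(M;\mathbb Q)=0$, a contradiction.
\end{proof}

\end{document}
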